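\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}

\title[Jet differentials and fundamental groups]{Jet differentials and non-amenable fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a projective manifold whose fundamental group is generically large and non-amenable has more twisted symmetric differentials than an abelian variety, by a power of the degree. For a surface without rational or elliptic curves, we deduce that the tautological bundle on $2$-jets is big on every second order differential equation. As a consequence, Lang's hyperbolicity conjecture holds for compact K\"ahler surfaces with infinite fundamental group. No finite dimensional representation of the group is needed.
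\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements}

Let $X$ be a complex projective manifold with fundamental group $\Gamma$ and universal covering $M$. The group $\Gamma$ is \emph{generically large} if some point of $M$ lies on no compact analytic subvariety of positive dimension \cite{Ca,Ko}.

Esnault asked whether $X$ carries a nonzero symmetric differential as soon as $\Gamma$ is infinite. Brunebarbe, Klingler and Totaro \cite{BKT} proved that it does when $\Gamma$ has a finite dimensional representation with infinite image. Such representations need not exist: Hu and Wu \cite{HW} have constructed projective surfaces whose fundamental group is infinite and has no nontrivial finite quotient. Our first result allows a fixed twist and makes no linearity assumption.

\begin{theorem}\label{growth}
Let $X$ be a projective manifold of dimension $n$ whose fundamental group is generically large and non-amenable. There are an ample line bundle $L$ and $\varepsilon>0$ such that, for all large $k$,
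\[ \sum_{j\le k}h^0(X,\Sym^j\Omega^1_X\otimes L)\ \ge\ k^{n+\varepsilon}. \]
\end{theorem}

For an abelian variety the sum has order $k^n$. In dimension two the gain $k^\varepsilon$ is enough to control jets of order two. Let $X_2\to X_1=\mathbb P(T_X)\to X$ be the Demailly--Semple tower and $H_2$ the tautological class of $X_2$, see section \ref{conv}.

\begin{theorem}\label{jets}
Let $X$ be a smooth surface of general type containing no curve of geometric genus $0$ or $1$. Assume that, for some ample line bundle $L$,
\begin{equation}\label{super}
\limsup_{s\to\infty}\ \frac1s\,h^0(X,\Sym^s\Omega^1_X\otimes L)=\infty .
\end{equation}
Then $H_2$ is big on every irreducible subvariety of $X_2$ which dominates $X_1$.
\end{theorem}

Lang \cite{La} conjectured that a projective manifold is Kobayashi hyperbolic if it receives no nonconstant map from an abelian variety. For surfaces of general type this follows from McQuillan's work \cite{MQ1} when $c_1^2>c_2$, and from \cite{NWY,Ya2} when the Albanese map is generically finite. The hyperbolicity theorems of \cite{Ya1,CDY} start from a linear representation of $\Gamma$; see the survey \cite{Deng}. Theorems \ref{growth} and \ref{jets} cover groups with Kazhdan's property (T), and a separate argument covers all other infinite groups.

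\begin{theorem}\label{lang}
Let $X$ be a compact K\"ahler surface with infinite fundamental group. If $X$ is not a torus and contains no curve of geometric genus $0$ or $1$, then $X$ is Kobayashi hyperbolic.
\end{theorem}

Section 2 proves Theorem \ref{growth}, by studying sections on the covering of $X\times X$ attached to the diagonal. Bounding sections on a covering by their jets along a compact subvariety is the method of Napier and Ramachandran \cite{NR}. Section 3 turns (\ref{super}) into a numerical criterion for bigness, by a variational argument in the spirit of \cite{BFJ,Yu}. In section 4 we apply the minimal model program for foliations to a second order equation on which $H_2$ is not big. The equation turns out to have no poles, which is impossible, and Theorem \ref{jets} follows. Section 5 deals with Brody curves and proves Theorem \ref{lang}.

All varieties are over $\C$. A class and its pull-backs have the same name.

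\section{Sections along the diagonal}

\subsection{Square integrable sections}
Fix a K\"ahler metric and a positive hermitian line bundle $A$ on $X$. All metrics on $M$ are pulled back from $X$. We use the $L^2$ estimates for $\bar\partial$ on the complete K\"ahler manifold $M$ \cite{De1}.

Let $L_0=K_X+NA$ with $N$ large, so that $L_0$ is positive. Solving $\bar\partial$ with a weight pulled back from $X$ with one logarithmic pole, we get a constant $C$ and, for every $x\in M$, a section $t_x\in H^0_{(2)}(M,L_0)$ with
\[ |t_x(x)|=1,\qquad \|t_x\|\le C,\qquad t_x(\gamma x)=0\ \text{ for }\gamma\in\Gamma\setminus\{1\}. \]
Fix $x_0\in M$ lying on no compact subvariety of positive dimension. Put $L_1=K_X+L_0+A$ and $\Hh=H^0_{(2)}(M,L_1)$. Statements like the next one go back to \cite{Ko,Ta}.

\begin{lem}\label{alljets}
The space $\Hh$ generates $k$-jets at $x_0$ for every $k$.
\end{lem}
\begin{proof}
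Let $V\subset H^0_{(2)}(M,L_0)$ consist of the sections vanishing to order at least $k+n$ at $x_0$. It has finite codimension. Evaluation at $x$ has norm at least $1/C$ and tends weakly to zero as $x\to\infty$. For $x$ in the base locus of $V$ these functionals lie in a finite dimensional space. So the base locus is compact, and $x_0$ is an isolated point of it.

Choose finitely many $u_i\in V$ with an isolated common zero at $x_0$. They are bounded and define a semipositive singular metric on $L_0$. This metric is smooth on a punctured neighborhood of $x_0$, and its multiplier ideal at $x_0$ lies in $\mathfrak m^{k+1}$. We cut off a local section with prescribed $k$-jet and correct it by solving $\bar\partial$ for this metric.
\end{proof}

The section $t=t_{x_0}^2$ is integrable, so $\sum_\gamma|\gamma t|$ is bounded. For $v\in\Hh$ consider the Poincar\'e series
\[ F_v(x,y)=\sum_{\gamma\in\Gamma}(\gamma t)(x)\,(\gamma v)(y). \]
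It is a holomorphic section of $2L_0\boxtimes L_1$ on $M\times M$, invariant under the diagonal action. Viewed as an $\Hh$-valued section in the variable $x$, it satisfies
\begin{equation}\label{Fv}
\|F_v(x)\|\le C\|v\|,\qquad F_v(\gamma x_0)=(\gamma t)(\gamma x_0)\otimes\gamma v .
\end{equation}

\subsection{Proof of Theorem \ref{growth}}
Let $\Pi$ be the orthogonal projection of $\Hh$ whose kernel consists of the sections with zero $k$-jet at $x_0$. By Lemma \ref{alljets} its rank is $r=\binom{n+k}{n}$. Let $\mu$ be the uniform measure on a finite symmetric generating set of $\Gamma$, of cardinality $a$. By Kesten's theorem \cite{Ke}, $\mu$ has norm $\rho<1$ in the regular representation. For $m\geq 1$ put
\[ T=\sum_\gamma \mu^{*m}(\gamma)\,\gamma^{-1}\Pi\gamma . \]
This positive operator has trace $r$ and rank at most $a^mr$. The representation $\Hh$ is contained in a multiple of the regular one, and so is the representation on Hilbert--Schmidt operators. Hence $\|T\|_{HS}\le\rho^m\sqrt r$.

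The eigenvalues smaller than $\delta=1/(2a^m)$ contribute at most $r/2$ to the trace. By the Cauchy--Schwarz inequality, the sum $V$ of the remaining eigenspaces satisfies
\begin{equation}\label{dimV}
\dim V\ge \frac{r}{4\rho^{2m}},\qquad \max_{|\gamma|\le m}\|\Pi\gamma v\|^2\ge\delta\|v\|^2\quad(v\in V).
\end{equation}

Suppose that $F_v$ vanishes to order greater than $2k$ at $(x_0,x_0)$. Then $G=\Pi F_v$ vanishes to order greater than $k$ at $x_0$, so $\|G\|\le C2^{-k}\|v\|$ on a fixed small ball $U$ around $x_0$. The two constants theorem gives $\theta\in(0,1)$, depending only on the geometry, such that
\[ \sup_{\gamma\sigma U}\|G\|\le C\,\big(\sup_{\gamma U}\|G\|\big)^{\theta}\big(\sup_M\|G\|\big)^{1-\theta} \]
for every $\gamma\in\Gamma$ and every generator $\sigma$. Iterating and using (\ref{Fv}), we obtain
\[ \|\Pi\gamma v\|\le C'\,2^{-k\theta^m}\|v\|\qquad(|\gamma|\le m), \]
with $C'$ independent of $k$ and $m$.

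Take $m=\lfloor\log k/(2\log\theta^{-1})\rfloor$. Then $k\theta^m\ge\sqrt k$, whereas $\delta^{-1}$ is bounded by a power of $k$. For large $k$ and $v\in V$, (\ref{dimV}) now forces $v=0$. In particular no $F_v$ with $v\in V\setminus\{0\}$ vanishes to order greater than $2k$ along the diagonal.

The leading term of an invariant section vanishing to order $j$ along the diagonal is a section of $\Sym^j\Omega^1_X\otimes L$ on $X$, where $L=2L_0+L_1$. Therefore
\[ \sum_{j\le 2k}h^0(X,\Sym^j\Omega^1_X\otimes L)\ge\dim V\ge \frac{r}{4\rho^{2m}} . \]
Since $\rho^{-2m}$ grows like a positive power of $k$, the theorem follows.\qed

\section{A numerical criterion for bigness}

\subsection{Conventions}\label{conv}
In this section and the next, $X$ is as in Theorem \ref{jets}. Its canonical class $K$ is ample, because $X$ has no rational curve.

We follow \cite{De2,DE}. Let $X_1$ be the space of tangent lines of $X$ and $H$ its tautological class, so that $H^0(X_1,sH+L)=H^0(X,\Sym^s\Omega^1_X\otimes L)$. By (\ref{super}), $H$ is pseudo-effective. For a class $\beta$ on $X$,
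\begin{equation}\label{cube}
K_{X_1}=2K-2H,\qquad (H+\beta)^3=K^2-c_2+3K\cdot\beta+3\beta^2 .
\end{equation}
The $\mathbb P^1$-bundle $X_2\to X_1$ parametrizes the lines in the contact distribution of $X_1$. The vertical lines form a section $\Sigma$, and
\begin{equation}\label{sigma}
H_2=H+\Sigma,\qquad \Sigma|_\Sigma=K-3H .
\end{equation}
Thus $X_2\setminus\Sigma$ is a torsor under the line bundle $3H-K$. If $x,y$ are coordinates on $X$, then $dy/dx$ is a fiber coordinate on $X_1$ and $d^2y/dx^2$ is an affine coordinate on this torsor.

A \emph{model} is a smooth projective threefold $Y$ with a generically finite morphism $p:Y\to X_1$. Every projection to $X$ is denoted by $\pi$.

Note that $H_2|_\Sigma=K-2H$ is not big. As is customary, $\Sigma$ is disregarded in Theorem \ref{jets}: the subvarieties considered there are those not contained in the locus $\Sigma$ of singular jets. If $H$ is big the theorem is then clear, since $\Sigma$ is effective and relatively ample. \emph{We assume from now on that $H$ is not big.}

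\begin{lem}[Bogomolov \cite{Bo}]\label{bog}
If $\beta$ is a rational class with $K+2\beta$ ample and $(H+\beta)^3>0$, then $H+\beta$ is big.
\end{lem}
\begin{proof}
For large divisible $m$, the divisor $m(K+2\beta)-K$ is effective. Serre duality then gives $h^2\le h^0$ for $\Sym^m\Omega^1_X(m\beta)$, and we conclude by Riemann--Roch.
\end{proof}

\subsection{A Morse inequality}
We need a uniform version of Siu's inequality.

\begin{lem}\label{morse}
Let $Y$ be a model, $A$ a very ample divisor on $Y$ and $\mathcal D\subset N^1(Y)$ a bounded set. There is a constant $C$ with the following property. Let $P$ be a nef divisor on a smooth blow-up $Z$ of $Y$. For all large $m$ and every divisor $D$ with class in $m\mathcal D$,
\[ (h^0-h^1)(Z,K_Z+mP+D)\ge\frac{m^3}6\Big(P^3+3P^2\cdot\frac Dm-C(P\cdot A^2+1)\Big). \]
In particular, for a divisor $D$ with class in $\mathcal D$, the class $P+D$ is pseudo-effective as soon as $P^3+3P^2\cdot D>C(P\cdot A^2+1)$.
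\end{lem}
\begin{proof}
Choose $b$ such that $bA+\mathcal D$ consists of ample classes. Let $S\subset Z$ be the pull-back of a general member of $|mbA|$ and put $N=mP+D+S$. Both $N$ and $N|_S$ are nef and big. By Kawamata--Viehweg vanishing,
\begin{align*}
(h^0-h^1)(K_Z+N-S)&=h^0(K_Z+N)-h^0\big(S,K_Z+N\big)\\
&\ge h^0(K_Z+N)-h^0(S,K_S+N)\\
&=2\chi(K_Z+N)-\chi(K_Z+N+S).
\end{align*}
This is $\frac16\big(2N^3-(N+S)^3\big)+O(m^2)$, uniformly in $D$. We expand in powers of $P$, and use that $|P\cdot E\cdot E'|\le C\,P\cdot A^2$ for $E,E'$ in a bounded set.
\end{proof}

\subsection{The linear form $\tau$}
Let $s$ run through a sequence realizing (\ref{super}). Let $P_s$ be the free part of $|sH+L|$ on a resolution of its base locus, and $A$ a very ample divisor on $X_1$. Then
\begin{equation}\label{sizes}
P_s\cdot A^2=O(s),\qquad P_s^2\cdot A/s\longrightarrow\infty .
\end{equation}
The first estimate holds because $sH+L-P_s$ is effective. For the second, the bound on the degree of a nondegenerate threefold gives
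\[ (P_s+A)^3\ge h^0(P_s+A)-3\ge h^0(sH+L)-3 . \]
The class $P_s-L-A$ is not pseudo-effective, since $H$ is not big. So Lemma \ref{morse} gives $P_s^3=O(P_s^2\cdot A+s)$, and (\ref{sizes}) follows.

The estimates (\ref{sizes}) persist after pull-back to a model $Y$, with $A$ now very ample on $Y$. The linear forms $D\mapsto P_s^2\cdot D/P_s^2\cdot A$ on $N^1(Y)$ are bounded. Let $\gamma_Y$ be the limit of a subsequence. It is nonnegative on pseudo-effective classes and positive on big classes. We put $\tau=\gamma_{X_1}$, and $\tau(D)=\tau(p_*D)$ for a class $D$ on a model.

\begin{prop}\label{tau}
We have $\tau(H)=0$ and $\tau(K)>0$. A divisor $D$ on a model satisfies $\tau(D)>0$ if and only if $sH+D$ is big for some $s>0$.
\end{prop}
\begin{proof}
Suppose that $\gamma_Y(D)>0$ and choose $m>0$ with $\gamma_Y(mD-L-A)>0$. By (\ref{sizes}) and Lemma \ref{morse}, $P_s+mD-L-A$ is pseudo-effective for some $s$. Hence $sH+mD$ is big. Taking $D=H$ on $X_1$ shows that $\tau(H)=0$. Since $H+cK$ is ample for large $c$, we get $\tau(K)>0$.

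If $sH+D$ is big, so is its push-forward, and then $\tau(D)>0$. Thus $\gamma_Y(D)>0$ implies $\tau(D)>0$. These two linear forms are therefore positive multiples of each other.
\end{proof}

\begin{prop}\label{X2big}
The class $H_2$ is big on $X_2$.
\end{prop}
\begin{proof}
Let $A$ be very ample on $X_1$. Choose an integer $a>0$ such that
\[ \tau\big(\tfrac a2(K-3H)-L-A\big)>0 . \]
Let $Z\to X_1$ be the blow-up carrying $P_s$, and consider on $Z\times_{X_1}X_2$ the divisor $K_Z+m(P_s-L-A+a\Sigma)$. By (\ref{sigma}), its direct image on $Z$ is filtered by the line bundles
\[ K_Z+mP_s+D_j,\qquad D_j=j(K-3H)-m(L+A),\qquad 0\le j\le ma . \]
The classes $D_j/m$ are bounded, with average $\frac a2(K-3H)-L-A$. The function $h^0-h^1$ is superadditive in short exact sequences. By Lemma \ref{morse} and (\ref{sizes}), our divisor is thus effective for a suitable $s$ and all large $m$.

It follows that $sH+a\Sigma-A$ is pseudo-effective on $X_2$. As $A+\eta\Sigma$ is ample for small $\eta>0$, a positive combination of the pseudo-effective classes $H$ and $\Sigma$ is big. So is their sum.
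\end{proof}

Define a nef class $\alpha\in N^1(X)$ by $\alpha\cdot\beta=\tau(\pi^*\beta)$, the pull-back being taken on $X_1$.

\begin{lem}\label{alpha}
We have $\alpha^2>0$.
\end{lem}
\begin{proof}
Recall that $\alpha\cdot K>0$. Suppose $\alpha^2=0$, and let $\beta$ be a rational class close to $t\alpha-K/4$, with $t$ large. By (\ref{cube}) and Lemma \ref{bog}, $H+\beta$ is big. But $\tau(H+\beta)=\alpha\cdot\beta<0$.
\end{proof}

By the Hodge index theorem, only finitely many irreducible curves are orthogonal to $\alpha$. We call their union $B$.

\section{Second order differential equations}

Consider an irreducible hypersurface of $X_2$, different from $\Sigma$, which dominates $X_1$. Let $p:Y\to X_1$ be a resolution of it and $P$ the pull-back of $\Sigma$ to $Y$. Thus $P$ is the polar divisor of the equation. We suppose throughout this section that $H+P$ is not big, and look for a contradiction. By Proposition \ref{tau}, $\tau$ vanishes on every component of $P$.

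\subsection{The foliation and its minimal model}

\begin{lem}
The map $p$ is birational.
\end{lem}
\begin{proof}
The map $Y\to X_2$ is a rational section $u$ of the pull-back of the torsor $X_2\setminus\Sigma$, regular off $P$. Its average $\bar u$ over the fibers of $p$ is a rational section on $X_1$, regular off $p(P)$. The difference $u-p^*\bar u$ is a rational section of $3H-K$, and $\tau$ vanishes on its poles. Since $\tau(3H-K)<0$, it is zero. So the hypersurface is the graph of $\bar u$.
\end{proof}

The section $\bar u$ is a foliation by curves $\F$ on $X_1$, with $K_\F=H+p_*P$. Hence $\tau(K_\F)=0$ on every birational model. The general leaf is not a rational curve, since it is not contracted by $\pi$.

We use the following theorem, which combines the resolution of McQuillan and Panazzolo \cite{MP} with the minimal model program of Cascini and Spicer \cite{CS}. \emph{A foliation by curves on a projective threefold, whose general leaf is not a rational curve, has a projective $\Q$-factorial klt birational model $Y'$ on which it has canonical singularities and nef canonical class.}

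We call this nef class $\Lambda$. A rational map from a klt variety to a projective variety without rational curves is a morphism \cite{HM}. So we have a morphism $\pi:Y'\to X$. After blowing up, we may assume that $Y$ dominates $Y'$.

Locally on $Y'$, after a finite cover which is \'etale in codimension one, the foliation is generated by a vector field $\xi$ without divisorial zeros. If $x,y$ are local coordinates on $X$, then on $Y$
\begin{equation}\label{D}
\Lambda=H+D,\qquad D=\min\big(\operatorname{div}\xi x,\ \operatorname{div}\xi y\big)\ge0 .
\end{equation}
Since the singularities are canonical, $D$ is bounded by the zero divisor of the natural map $H\to K_\F$ on $Y$. In particular $\tau(\Lambda)=0$, and every component of $D$ is either $p$-exceptional or a component of $P$.

\begin{lem}\label{square}
On $N^1(Y)$, the form $\tau$ is a positive multiple of $E\mapsto\Lambda^2\cdot E$.
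\end{lem}
\begin{proof}
The classes $P_s$ and $s\Lambda+L$ are nef, and the second exceeds the first by an effective divisor. So $P_s^2\cdot A\le(s\Lambda+L)^2\cdot A$, and (\ref{sizes}) gives $\Lambda^2\cdot A>0$. If $\Lambda^2\cdot E>0$, then $s\Lambda+E$ is pseudo-effective for large $s$ by Lemma \ref{morse}, whence $\tau(E)\ge0$. The two nonzero forms are thus proportional.
\end{proof}

The next lemma is the usual adjunction for foliations by curves.

\begin{lem}\label{adj}
Let $T\subset Y'$ be a prime divisor and $S$ its normalization.
\begin{enumerate}
\item If $T$ is not invariant, then $(\Lambda+T)|_S$ is $\Q$-effective.
\item If $T$ is invariant and $\G$ is the induced foliation on $S$, then $\Lambda|_S=K_\G+Z_0$ with $Z_0\geq0$. A curve of $S$ which maps into another invariant prime divisor is $\G$-invariant or is a component of $Z_0$.
\end{enumerate}
\end{lem}
\begin{proof}
We work on a local cover as above, on which $T$ has a reduced equation $h$. In case (1), a power of $\xi h|_{\{h=0\}}$ descends and defines the required section.

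In case (2), $\xi$ lifts to the normalization $\tilde S$ of $\{h=0\}$ by Seidenberg's theorem \cite{Se}. Near a general point of a curve $Z\subset S$, the map $\tilde S\to S$ reads $(u,v)\mapsto(u^r,v)$. A generator of $\G$ pulls back to a vector field $\zeta$ which may have a pole along $\{u=0\}$ but does not vanish there. So $\xi=g\zeta$ with $g$ holomorphic, and the zeros of $g$ define $Z_0$. If $Z$ maps into another invariant divisor, then $\xi$ is tangent to $\{u=0\}$. So is $\zeta$, unless $g$ vanishes there.
\end{proof}

\subsection{Horizontal poles}

\begin{prop}\label{horizontal}
No component of $P$ dominates $X$.
\end{prop}
\begin{proof}
Let $G$ be such a component. Its image $G'$ in $Y'$ dominates $X$, hence is a divisor. Let $G^*$ be the pull-back of $G'$ to $Y$.

Put $w=\xi x\cdot\xi^2y-\xi y\cdot\xi^2x$. Where $dy/dx$ is regular, $P$ is the polar divisor of $d^2y/dx^2=w/(\xi x)^3$. With the symmetric statement, this gives
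\begin{equation}\label{D2}
3D-P=\min\big(3\operatorname{div}\xi x,\ 3\operatorname{div}\xi y,\ \operatorname{div}w\big)\ge0 .
\end{equation}
So $G$ is a component of $D$, that is, $d\pi(\xi)$ vanishes along $G'$. As $G'\to X$ is generically \'etale, $G'$ is not invariant.

Let $b$ be the coefficient of $G$ in $3D-P$. The three divisors in (\ref{D2}) are pulled back from $Y'$, where each is at least $bG'$. Hence $R=3D-P-bG^*$ is effective and does not contain $G$. By (\ref{sigma}) we have $(3H+P)|_G=K|_G$. Therefore
\[ (3+b)\Lambda|_G=K|_G+b(\Lambda+G^*)|_G+R|_G . \]
By Lemma \ref{adj} (1), the nef class $\Lambda|_G$ is big, so $\Lambda^2\cdot G>0$. This contradicts $\tau(G)=0$, by Lemma \ref{square}.
\end{proof}

A prime divisor of $X_1$ which does not dominate $X$ has the form $\pi^{-1}(C)$, and $\tau$ vanishes on it only if $C\subset B$. Thus $p_*P$ lies over $B$. Over $X\setminus B$, the effective divisor $D=\Lambda-H$ is then $p$-exceptional and $p$-nef. By the negativity lemma,
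\begin{equation}\label{DoverB}
D\ \text{ is supported over } B .
\end{equation}

\subsection{Vertical poles}
Let $q(E,E')=\Lambda\cdot E\cdot E'$ on $N^1(Y')$. Call a class $E$ \emph{small} if $\Lambda^2\cdot E=0$. The classes $\Lambda$, the push-forward of $H$, and all prime divisors over $B$ are small, by Lemma \ref{square}.

By the Hodge index theorem, $q$ has at most one positive eigenvalue. The class $\Lambda$ is isotropic and is not in the kernel of $q$. Also $q(\alpha,\alpha)>0$ by Lemma \ref{alpha} and (\ref{D}), and every divisor over $B$ is orthogonal to $\alpha$. We deduce:
\begin{enumerate}
\item[(a)] a small class $E$ with $q(E,E)\ge0$ is orthogonal to all small classes;
\item[(b)] an $\R$-divisor $E$ supported over $B$ with $q(E,E)\ge0$ lies in the kernel of $q$.
\end{enumerate}
By Lemma \ref{adj} (1), a small prime divisor $T$ which is not invariant has $q(T,T)\ge0$. If $T$ lies over $B$, then (b) gives $\Lambda\cdot T\cdot A=0$ for $A$ ample. Hence:
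\begin{enumerate}
\item[(c)] a prime divisor $T$ over $B$ is invariant or satisfies $\Lambda|_T\equiv0$.
\end{enumerate}

\begin{lem}\label{orth}
Let $G,T\subset Y'$ be small prime divisors. If $T$ lies over $B$ and $G$ does not, then $q(G,T)=0$.
\end{lem}
\begin{proof}
By (a) and (c) we may assume that $G$ and $T$ are invariant. We show that $\Lambda$ has degree zero on every curve of $G\cap T$. Since $G$ is small and does not lie over $B$, its strict transform in $Y$ is $p$-exceptional or dominates $X$.

Suppose it is $p$-exceptional. If it maps to a point of $X$, then $G\cap T$ is empty. Otherwise $p$ maps it onto a curve. By (\ref{DoverB}), $\Lambda$ has degree zero on the general fiber of this map. Being nef, it has degree zero on every component of every fiber. The curves lying over $B$ are such components.

Suppose now that $G$ dominates $X$. Its normalization $S$ is of general type. Write $\ell=\Lambda|_S=K_\G+Z_0$ as in Lemma \ref{adj} (2). The class $\ell$ is nef with $\ell^2=0$, and we may assume $\ell\not\equiv0$.

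We use the classification of foliations on surfaces \cite{MQ2,Bru}. On a smooth surface of general type, the canonical class of a reduced foliation is pseudo-effective, and its Zariski positive part $\kappa$ is nonzero. If $\kappa^2=0$, there are two possibilities.
\begin{itemize}
\item The foliation is Hilbert modular, and $\kappa$ has degree zero on every invariant curve.
\item The foliation is birationally a finite quotient of a product fibration $C_1\times C_2\to C_2$, and every invariant curve of positive $\kappa$-degree is the image of some $C_1\times\{t\}$.
\end{itemize}
We apply this to a reduced model of $(S,\G)$. From $\ell^2=0$ we get $\ell\cdot Z_0=0$ and $\ell\cdot\kappa=0$. So $\kappa$ is proportional to $\ell$, and $\kappa^2=0$.

Let $Z\subset S$ be a curve mapping into $T$, with $\ell\cdot Z>0$. It is not a component of $Z_0$, so it is $\G$-invariant. We are therefore in the second case, and $Z$ is the image of some $C_1\times\{t\}$. The dominant map $C_1\times C_2\dashrightarrow X$ is a morphism, since $X$ has no rational curve. The curves $C_1\times\{t\}$ are homologous, and the general one has positive $\alpha$-degree. So none of them maps into $B$, a contradiction.
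\end{proof}

\begin{prop}\label{Bempty}
The set $B$ is empty.
\end{prop}
\begin{proof}
Let $C$ be a component of $B$, with normalization $\tilde C$. Let $D'$ be the push-forward of $D$ to $Y'$.

Since $\Lambda$ has positive degree on the general fiber of $\pi$, we have $\Lambda\cdot\pi^*C\cdot K>0$. Choose a component $T$ of $\pi^*C$ with $\Lambda\cdot T\cdot K>0$. It dominates $C$, and it is invariant by (c).

We claim that $T$ is a component of $D'$. Otherwise $d\pi(\xi)$ is not identically zero on $T$, so the foliation $\G$ of the normalization $S$ is generically transverse to the fibers of $S\to\tilde C$. Then $K_\G-K_{\tilde C}$ is effective, and Lemma \ref{adj} (2) gives
\[ \Lambda^2\cdot T\ge\Lambda|_S\cdot K_{\tilde C}>0, \]
because $\tilde C$ has genus at least two. But $T$ is small. The claim follows.

Now use that $H$ is pseudo-effective. We push its divisorial Zariski decomposition \cite{Na} from $Y$ to $Y'$ and obtain
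\[ \Lambda-D'\equiv Q+N . \]
Here $N$ is an effective $\R$-divisor and $Q$ lies in the closed cone spanned by linear systems without fixed components. In particular $q(Q,Q)\ge0$. The class $Q$ and all components of $F=D'+N$ are small, since they are pseudo-effective and $Q+F\equiv\Lambda$. By (a), $F\equiv\Lambda-Q$ is orthogonal to all small classes.

Let $F_B$ be the part of $F$ lying over $B$. By Lemma \ref{orth},
\[ q(F_B,F_B)=q(F,F_B)=0 . \]
So $\Lambda\cdot F_B\cdot K=0$ by (b). This is impossible, as $F_B$ is effective and contains $T$.
\end{proof}

\subsection{End of proof of Theorem \ref{jets}}
By Propositions \ref{horizontal} and \ref{Bempty}, we have $p_*P=0$. The section $\bar u$ of the torsor $X_2\setminus\Sigma$ is regular in codimension one, hence everywhere. So $\F$ is a regular foliation of $X_1$ with $K_\F=H$. By (\ref{cube}) its normal bundle has first Chern class $3H-2K$, and Bott's vanishing theorem \cite{Bott} gives
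\[ 0=(3H-2K)^3=9K^2-27c_2 . \]
This is the relation of Kobayashi and Ochiai \cite{KO} for a holomorphic projective connection. It implies $H^3=K^2-c_2>0$, so $H$ is big by Lemma \ref{bog}, contrary to our assumption. Hence $H_2$ is big on the hypersurface we started from. Proposition \ref{X2big} covers $X_2$ itself.\qed

\section{Brody curves}

For a nonconstant map $f:\C\to X$, we denote by $f_{[1]}$ and $f_{[2]}$ its lifts to $X_1$ and $X_2$. The disc of center $a$ and radius $R$ is $\Delta(a,R)$.

\subsection{Uniformly immersed curves}

\begin{prop}\label{isolated}
Let $X$ be a smooth projective surface with $K_X$ ample, and let $f:\C\to X$ satisfy $0<\inf|f'|\le\sup|f'|<\infty$. Then $f(\C)$ lies in an algebraic curve.
\end{prop}
\begin{proof}
Let $\mathcal B$ be the closure of the set of translates of $f$, for locally uniform convergence. It is compact, and its elements obey the same bounds as $f$. Fix a metric of negative curvature on $\det T_X$. We show that nearby elements of $\mathcal B$ have the same image.

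\emph{Local description.} In a finite atlas of $X$, every curve of $\mathcal B$ is locally a graph of small slope over a disc of uniform radius in its tangent line. After rescaling the variable once and for all, we therefore have charts
\[ \Delta(a,8)\times\Delta(0,1)\to X,\qquad (z,0)\mapsto g(z), \]
for $g\in\mathcal B$ and $a\in\C$, with uniform bounds and with the following property. If $h\in\mathcal B$ and $h_{[1]}(\zeta)$ is close enough to $g_{[1]}(a)$, then the branch of $h$ at $\zeta$ contains the graph of a holomorphic function $s_a:\Delta(a,7)\to\Delta(0,1)$.

Fix a small $\eta>0$. We say that $h$ \emph{follows} $g$ on a disc $U$ if there is a continuous map $\varphi:U\to\C$ such that $h_{[1]}(\varphi(z))$ is within $\eta$ of $g_{[1]}(z)$, and
\[ v(z)=\exp_{g(z)}^{-1}h(\varphi(z)) \]
is orthogonal to the complex line spanned by $g'(z)$. By the implicit function theorem, two such maps $\varphi$ which agree at a point agree near it.

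Put $u=\log|g'\wedge v|$, so that $u\le0$. For $a\in U$ and $z\in U\cap\Delta(a,6)$, both $s_a$ and $s_a'$ are $O(\eta)$ at $z$, and
\[ u(z)=\log|s_a(z)|+\psi_a(z)+O(\eta). \]
Here $\psi_a$ is the logarithm of the norm of the coordinate frame of $\det T_X$ along $g$. Its Laplacian has a uniform positive lower bound. So for small $\eta$ there is a uniform $c>0$ such that
\begin{equation}\label{mean}
u(a)+2c\le\frac1{2\pi}\int_0^{2\pi}u(a+e^{it})\,dt\qquad\text{whenever }\overline{\Delta(a,1)}\subset U .
\end{equation}

\emph{Continuation.} Let $U=\Delta(0,R)$. By (\ref{mean}), the upper semicontinuous function $u-c|z|^2$ attains its maximum over $\{|z|\le R-1\}$ at a point with $|z|\ge R-2$. Hence
\begin{equation}\label{decay}
u(z)\le c\big(|z|^2-(R-2)^2\big)\qquad(|z|\le R-1).
\end{equation}
If $|a|=R-4$, this gives $|s_a|=O(e^{-cR})$ on $\Delta(a,1)$. By the three circles theorem, $|s_a|=O(e^{-c'R})$ on $\Delta(a,6)$, with $c'>0$ uniform.

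So there is a uniform $R_0$ such that, for $R\ge R_0$, the map $\varphi$ extends to each of the discs $\Delta(a,5)$. These extensions agree on overlaps, and $h$ follows $g$ on a disc strictly larger than $U$. Consequently, if $h$ follows $g$ on $\Delta(0,R_0)$, it does so on every disc. Then $u\equiv-\infty$ by (\ref{decay}), that is, $g=h\circ\varphi$.

\emph{Conclusion.} If $g$ and $h$ are close in $\mathcal B$, then $h$ follows $g$ on $\Delta(0,R_0)$ with $|\varphi(0)|<1$. By compactness, the set $E=\{g(0):g\in\mathcal B\}$ is a finite union of sets $h_i(\overline{\Delta(0,1)})$. It also contains every $h_i(\C)$. Near each of its points, $E$ is therefore a finite union of germs of curves. So $E$ is a compact analytic curve, and it contains $f(\C)$.
\end{proof}

\subsection{Proof of Theorem \ref{lang}}
By the Enriques--Kodaira classification, the hypotheses force $X$ to be of general type, with $K_X$ ample. Suppose that $X$ is not hyperbolic. By Brody's lemma \cite{Br} there is a nonconstant $f:\C\to X$ with bounded derivative. It is Zariski dense, since all curves of $X$ have geometric genus at least two.

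McQuillan \cite{MQ1} proved that an entire curve tangent to a foliation on a surface of general type is not Zariski dense. Hence $f_{[1]}$ is Zariski dense in $X_1$. Indeed, its closure would otherwise be a surface dominating $X$, with a tautological foliation tangent to $f_{[1]}$.

Assume first that $\Gamma$ does not have property (T). By \cite{Mo,KS}, there is then a nonzero holomorphic $1$-form $\omega$ on $X$ with values in a flat unitary Hilbert bundle. As in Green's argument for tori \cite{Gr}, $\omega(f')$ is a bounded entire function with values in a Hilbert space, so it is constant. The constant is nonzero, because $f_{[1]}$ is Zariski dense. Thus $|f'|$ is bounded below, contradicting Proposition \ref{isolated}.

Assume now that $\Gamma$ has property (T). Being infinite, it is non-amenable. It is also generically large. Otherwise the Shafarevich map \cite{Ca,Ko} would be a fibration over a curve whose general fiber has finite image in $\Gamma$. The orbifold fundamental group of the base would be an infinite quotient of $\Gamma$, and such a group never has property (T).

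So (\ref{super}) holds by Theorem \ref{growth}. The Zariski closure of $f_{[2]}$ dominates $X_1$ and is not contained in $\Sigma$. By Theorem \ref{jets}, $H_2$ is big on it. If $T(r)$ is the characteristic function of $f_{[1]}$ for an ample class, we get
\[ T_{f_{[2]}}(r,H_2)\ge cT(r)-O(1) \]
for some $c>0$. The tautological inequality \cite{MQ1} bounds the left side by $O(\log T(r)+\log r)$ outside a set of finite measure. Hence $T(r)=O(\log r)$ and $f$ is rational, a contradiction.\qed

\begin{coro}
An aspherical compact K\"ahler surface whose fundamental group contains no copy of $\Z^2$ is Kobayashi hyperbolic.
\end{coro}
\begin{proof}
The K\"ahler class comes from $H^2(\Gamma,\R)$ and is nonzero on every curve. So there is no rational curve, and the fundamental group of a curve of geometric genus one would have an image of rank two.
\end{proof}

\subsection{Concluding remarks}
Theorem \ref{growth} does not answer Esnault's question, because we cannot remove the twist $L$. Nor do we obtain the Green--Griffiths conjecture for surfaces that contain rational or elliptic curves. The absence of rational curves is what makes $Y'\dashrightarrow X$ a morphism, and the absence of elliptic curves is used in Proposition \ref{Bempty}.

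\end{document}
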